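\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\renewcommand{\theenumi}{\roman{enumi}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\<{\langle}
\def\>{\rangle}
\newcommand{\kk}{\Bbbk}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\BQ}{\operatorname{B}_{\QQ}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\chr}{\operatorname{char}}
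\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\epsilon}
\newcommand{\defi}[1]{{\upshape\sffamily #1}}

\title[Betti diagrams over a complete intersection]{The cone of Betti diagrams over a complete intersection of codimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Boij--S\"oderberg theory does not extend to a standard graded complete intersection of codimension at least four, once the degrees of its equations avoid finitely many hyperplanes. The cone of Betti diagrams over such a ring is not closed, and it determines the characteristic of the ground field. In characteristic zero, no algorithm decides membership in it. These facts follow from a universality theorem, which identifies the dimension vectors of the modules over an arbitrary finitely presented ring with a linear family of Betti diagrams.
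\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Boij and S\"oderberg proposed to classify the Betti diagrams of graded modules only up to a rational multiple \cite{BS08}. Over a standard graded polynomial ring, this problem has a complete solution \cite{EFW,ES09,BS12}. The diagrams span a cone whose extremal rays come from pure resolutions. This cone is cut out by explicit halfspaces, it does not depend on the ground field, and a greedy algorithm decides whether a given diagram belongs to it.

Berkesch, Burke, Erman, and Gibbons began the extension of the theory to rings with infinite resolutions. They found the extremal rays, the halfspaces, and a decomposition algorithm for $\kk[x]/\<x^n\>$ and for quadric hypersurface rings in two variables \cite{BBEG}. The cone has since been determined for a few other rings, including rational normal curves \cite{KS}, three points in the plane \cite{GS}, and Cohen--Macaulay rings of minimal multiplicity and dimension at most one \cite{AK}. Pure resolutions over quadrics of odd rank are constructed in \cite{SV}. For modules of finite projective dimension, the theory extends to every Cohen--Macaulay ring with a linear Noether normalization \cite{IMW}; see also \cite{EE}. On the other hand, extremal rays need not be pure \cite[Proposition~1.4]{BBEG}, \cite{AJK}. This does not rule out a description by other rays, and the general problem has remained open; see \cite[\S3]{ErS} and \cite[\S1]{AJK}.

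Complete intersections are the natural class for such a program. The standard resolution used in \cite{BBEG} is available over all of them, and every Betti diagram has a rational generating function. In this paper we prove that, in codimension at least four and for almost all degrees, the program cannot be carried out.

Let $R$ be a standard graded algebra over a field $\kk$. All $R$-modules are finitely generated and graded. Let $\VV$ be the space of rational matrices $(v_{i,j})$, with $i\in\NN$ and $j\in\ZZ$, that have finitely many nonzero entries in each column $i$. The \defi{Betti diagram} $\beta^R(M)\in\VV$ of a module $M$ has entries $\beta^R_{i,j}(M)=\dim_\kk\Tor_i^R(M,\kk)_j$, and the \defi{cone of Betti diagrams} is the positive rational hull
\[
\BQ(R):=\pos\{\beta^R(M)\mid M\text{ an $R$-module}\}\subseteq\VV .
\]
We call positive integers $e_1,\dots,e_c$ \defi{$r$-independent} if
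\[
p+\alpha_1e_1+\dots+\alpha_ce_c\neq0
\]
for all integers $p,\alpha_1,\dots,\alpha_c$ in $[-r,r]$ that are not all zero. This condition removes finitely many hyperplanes from the set of degrees. For instance, it holds for $e_i=(r+1)^i$.

\begin{thm}\label{thm:ci}
Fix $n\geq c\geq4$. There is an integer $r$ such that the following hold for every field $\kk$ and every complete intersection $R=\kk[x_1,\dots,x_n]/\<f_1,\dots,f_c\>$ defined by forms of $r$-independent degrees.
\begin{enumerate}
\item\label{it:closed} The intersection of $\BQ(R)$ with some two-dimensional subspace of $\VV$ is not closed. In particular, $\BQ(R)$ is not an intersection of halfspaces $\{\varphi\geq0\}$.
\item\label{it:char} If $R'$ is a complete intersection with the same $n$ and the same degrees over a field of a different characteristic, then $\BQ(R')\neq\BQ(R)$.
\item\label{it:undec} If $\chr\kk=0$, then there are $R$-modules $M_1,M_2,M_3$ such that no algorithm decides, given $(a_1,a_2,a_3)\in\ZZ^3$, whether $\sum a_i\beta^R(M_i)$ lies in $\BQ(R)$.
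\end{enumerate}
\end{thm}

Nothing is assumed about the regular sequence except its degrees. The theorem thus applies to Artinian monomial rings $\kk[x_1,\dots,x_4]/\<x_1^{e_1},\dots,x_4^{e_4}\>$ as well as to smooth projective varieties.

Theorem~\ref{thm:ci} follows from our main result, in which the polynomial ring may be replaced by any standard graded algebra. Let $\Lambda$ be a finitely presented associative ring, equipped with orthogonal idempotents $\e_1,\dots,\e_s$ whose sum is $1$. The \defi{dimension vector} of a finite dimensional $\Lambda\otimes_\ZZ\kk$-module $U$ is $(\dim\e_1U,\dots,\dim\e_sU)$. We write $D_\kk(\Lambda)\subseteq\NN^s$ for the set of all such vectors.

\begin{thm}\label{thm:universal}
Let $\Lambda$ be as above, and let $A$ be a standard graded algebra over any field $\kk$. There is an integer $r$ with the following property. If $R$ is the quotient of $A$ by a regular sequence of $c\geq4$ forms of $r$-independent degrees, then there is an injective linear map $L\colon\QQ^s\to\VV$ such that, for all $d\in\ZZ^s$,
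\[
L(d)\text{ is the Betti diagram of an $R$-module}\iff d\in D_\kk(\Lambda).
\]
Consequently, $L^{-1}(\BQ(R))=\pos(D_\kk(\Lambda))$.
\end{thm}

We say that a cone is \defi{recursively enumerable} if it is the positive hull of a recursively enumerable subset of $\NN^s$. A single ring exhibits all such cones of a given dimension.

\begin{thm}\label{thm:re}
Fix $s\geq1$ and a standard graded algebra $A$ over a field of characteristic zero. There is an integer $r$ with the following property. If $R$ is the quotient of $A$ by a regular sequence of $c\geq4$ forms of $r$-independent degrees, then every recursively enumerable cone in $\QQ^s$ equals $L^{-1}(\BQ(R))$ for some injective linear map $L\colon\QQ^s\to\VV$.
\end{thm}

For these rings, working up to a multiple can make the classification harder. If $\kk$ is algebraically closed, then one can decide whether $L(d)$ in Theorem~\ref{thm:universal} is a Betti diagram, since this amounts to solving finitely many polynomial equations. It is the existence of a realizable multiple that is undecidable. Nor does it help to discard all but finitely many columns, or to restrict to maximal Cohen--Macaulay modules, as is done for hypersurfaces in \cite[\S3]{BBEG}. Our obstructions involve a bounded number of columns, and the modules we construct are maximal Cohen--Macaulay whenever $R$ is Cohen--Macaulay.

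The main step is Theorem~\ref{thm:main}. It produces Betti diagrams that record $\dim(X_u+Y_v)$ for two arbitrary families of subspaces of a vector space, and that depend on no other invariant of these families. The two families are placed along two skew lines in the $\mathbb P^3$ of four cohomology operators. Independence of the degrees forces any module with such a diagram to carry a multigrading on an initial part of its $\Ext$ complex, and from this we recover the subspaces.

Several ingredients come from earlier work. We use $\Ext$ as a complex over the ring of cohomology operators, as in \cite{AB}. Building modules by taking cones on these operators and passing to a syzygy follows \cite{AI,Ber,BP}. The use of four gradings was suggested by the universality of quadruples of flags, due to Billey and Vakil \cite{BV}. To pass from rings to subspaces we use a matrix form of von Staudt's construction, as in \cite{KPY}, and a simple version of the inflation technique with which K\"uhne and Yashfe proved that multilinear representability of matroids is undecidable \cite{KY}. For rank functions of subspace arrangements, the failure of closedness is proved in \cite{LRC}.

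Our method says nothing about codimension at most three, and so it does not settle the case of hypersurfaces. It also excludes special degrees, such as equal ones, and it does not address the problem on tails of resolutions in \cite[\S3]{ErS}. In positive characteristic we prove undecidability only when the degrees are part of the input (Corollary~\ref{cor:anyfield}).

We prove Theorem~\ref{thm:main} in \S\ref{sec:res} and deduce Theorem~\ref{thm:universal} in \S\ref{sec:config}. Theorems~\ref{thm:ci} and~\ref{thm:re} are proved in \S\ref{sec:alg}, using three finitely presented rings that are constructed in Appendix~\ref{sec:rings}.

\section{Resolutions modulo a regular sequence of length at least four}\label{sec:res}

Let $S:=\kk[x_1,\dots,x_n]$, let $A$ be a quotient of $S$ by forms of degree at least $2$, and let $R:=A/\<f_1,\dots,f_c\>$, where $c\geq4$ and the $f_k$ are a regular sequence of forms of degrees $e_k$. In particular, $n\geq4$. Let $\kappa\geq1$ be the least positive integer such that $\beta^S_{i,j}(A)=0$ for all $i$ and all $j>\kappa$. A reader interested only in complete intersections may take $A=S$ and $\kappa=1$. We fix $m\geq0$, set
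\[
h:=4m+n+8\qquad\text{and}\qquad r:=8\kappa h,
\]
and assume throughout this section that $e_1,\dots,e_c$ are $r$-independent. This forces $e_k\geq2$.

\begin{defn}\label{def:config}
A \defi{configuration of size $m$} is a finite dimensional $\kk$-vector space $V$ with subspaces $X_0,\dots,X_m$ and $Y_0,\dots,Y_m$, where $X_0=Y_0=0$. Its \defi{corank matrix} $\rho$ has entries
\[
\rho_{u,v}:=\dim V/(X_u+Y_v)\qquad(0\leq u,v\leq m).
\]
We also put $X_\infty=Y_\infty=V$. Accordingly, for any $\rho\in\QQ^{(m+1)\times(m+1)}$ we put $\rho_{u,v}=0$ if $u$ or $v$ is $\infty$.
\end{defn}

For an integer vector $\alpha$, we write $|\alpha|$ for the sum of its entries and $\|\alpha\|$ for their largest absolute value. The inequalities $\alpha\geq0$ and $\alpha<0$ are meant in every entry. The vectors $a\in\ZZ^2$ with $a<0$ and $|a|=-m-2$ are
\[
a^u:=(-1-u,\,-1-m+u)\qquad(0\leq u\leq m).
\]
For $a<0$ in $\ZZ^2$, set $\tau(a):=u$ if $a=a^u$, set $\tau(a):=0$ if $|a|<-m-2$, and set $\tau(a):=\infty$ if $|a|>-m-2$. For $q\in\ZZ$ and $\alpha=(a,b)\in\ZZ^2\times\ZZ^2$, we define a functional on matrices $\rho$ by
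\[
\gamma^q_\alpha(\rho):=
\begin{cases}
\rho_{0,0}&\text{if }q=0,\ a\geq0,\ b\geq0,\\
\rho_{0,0}-\rho_{\tau(a),0}&\text{if }q=1,\ a<0,\ b\geq0,\\
\rho_{0,0}-\rho_{0,\tau(b)}&\text{if }q=1,\ a\geq0,\ b<0,\\
\rho_{0,0}-\rho_{\tau(a),0}-\rho_{0,\tau(b)}+\rho_{\tau(a),\tau(b)}&\text{if }q=2,\ a<0,\ b<0,\\
\rho_{\tau(a),\tau(b)}&\text{if }q=3,\ a<0,\ b<0,\\
0&\text{otherwise.}
\end{cases}
\]
If $\rho$ is a corank matrix, then the first five values are the dimensions of
\[
V,\qquad X_{\tau(a)},\qquad Y_{\tau(b)},\qquad X_{\tau(a)}\cap Y_{\tau(b)},\qquad V/(X_{\tau(a)}+Y_{\tau(b)}).
\]

\begin{defn}\label{def:Phi}
A \defi{multidegree} is a vector $\lambda=(\alpha,\alpha',p)\in\ZZ^4\times\ZZ^{c-4}\times\ZZ$. Its \defi{weight} $\wt(\lambda)$ is its dot product with $(e_1,\dots,e_c,1)$. We identify $\alpha\in\ZZ^4$ with $(\alpha,0,0)$. For $i\geq0$, a \defi{term in column $i$} is a triple $(l,q,\lambda)$ such that $\beta^A_{l,p}(\kk)\neq0$, the functional $\gamma^q_\alpha$ is nonzero, $|\alpha|\geq-h$, $\alpha'\geq0$, and
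\begin{equation}\label{eq:column}
i=h+l+q+2|\alpha|+2|\alpha'|.
\end{equation}
We define a linear map $\Phi\colon\QQ^{(m+1)\times(m+1)}\to\VV$ by
\[
\Phi(\rho)_{i,j}:=\sum\beta^A_{l,p}(\kk)\,\gamma^q_\alpha(\rho),
\]
where the sum is over the terms in column $i$ with $\wt(\lambda)=j$. Each column has finitely many terms, by Lemma~\ref{lem:bounds} below.
\end{defn}

\begin{example}
Let $A=S$, $n=c=4$, $m=0$, and $\rho=(1)$. Then $\sum\Phi(\rho)_{i,j}y^{i-h}z^j$ consists of the terms of $y$-degree at least $-h$ in
\[
(1+yz)^4\Big(\sum_{\alpha\geq0}y^{2|\alpha|}z^{\wt(\alpha)}+\sum_{\alpha<0}y^{2|\alpha|+3}z^{\wt(\alpha)}\Big).
\]
The two sums give the two halves of the complete resolution of $\kk$ over the Artinian Gorenstein ring $R$. Thus $\Phi(\rho)$ is the Betti diagram of the $h$th cosyzygy of $\kk$.
\end{example}

\begin{thm}\label{thm:main}
The map $\Phi$ is injective, and the following are equivalent for $\rho\in\QQ^{(m+1)\times(m+1)}$:
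\begin{enumerate}
\item\label{it:config} $\rho$ is the corank matrix of a configuration over $\kk$.
\item\label{it:betti} $\Phi(\rho)$ is the Betti diagram of an $R$-module.
\item\label{it:columns} $\Phi(\rho)$ agrees with the Betti diagram of an $R$-module in columns $0,\dots,h+3$.
\end{enumerate}
\end{thm}

Clearly \eqref{it:betti} implies \eqref{it:columns}. We show that \eqref{it:config} implies \eqref{it:betti} in Lemma~\ref{lem:realize}, and that \eqref{it:columns} implies \eqref{it:config} in Lemma~\ref{lem:recover}. Both arguments use the \defi{standard resolution} of Shamash and Eisenbud \cite{Sha}, \cite[\S7]{Eis}, which we recall first.

Let $\widetilde P:=\kk[t_1,\dots,t_c]$, where $t_k$ has bidegree $(2,e_k)$, and let $\widetilde P^\vee$ be its graded dual. Let $\bU$ be a graded $A$-free resolution of an $R$-module $M$. There are homogeneous maps $\sigma_\mu\colon\bU_i\to\bU_{i+2|\mu|-1}$, for $\mu\in\NN^c$, such that $\sigma_0$ is the differential and $\sum\sigma_\mu t^\mu$ has square $\sum f_kt_k$. For any such maps, $R\otimes_A\bU\otimes_\kk\widetilde P^\vee$ with differential $\sum\sigma_\mu\otimes t^\mu$ is an $R$-free resolution of $M$. The $t_k$ act on it as commuting chain maps.

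We also need some bounds on degrees. Let $\Omega\subseteq\NN^2$ consist of $(0,0)$ and the pairs $(l,p)$ with $1\leq p\leq\kappa l$. This set is closed under addition.

\begin{lemma}\label{lem:bounds}\leavevmode
\begin{enumerate}
\item\label{it:k} If $\beta^A_{l,p}(\kk)\neq0$, then $(l,p)\in\Omega$.
\item\label{it:M} If $M$ is an $R$-module and $\beta^A_{i,j}(M)\neq0$, then
\[
(i,j)=(i',j')+\sum_{k\in T}(1,e_k)+(l',p')
\]
for some $T\subseteq\{1,\dots,c\}$ and $(l',p')\in\Omega$, where $\beta^R_{i',j'}(M)\neq0$ and $i'+|T|\leq n$.
\item\label{it:terms} Each column has finitely many terms. A term in a column $i\leq h+3$ satisfies $\|(\alpha,\alpha')\|\leq h+1$ and $0\leq p\leq\kappa(2h+3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\cP^A_M:=\sum\beta^A_{i,j}(M)y^iz^j$, and let $\preceq$ denote coefficientwise inequality. We have
\[
\cP^A_M\preceq\frac{\cP^S_M}{1-y(\cP^S_A-1)}
\qquad\text{and}\qquad
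\cP^S_M\preceq\cP^R_M\cdot\prod_{k=1}^c(1+yz^{e_k})\cdot\cP^S_A.
\]
The first is the graded form of Serre's inequality \cite[Proposition~3.3.2]{Avr}. The second follows from the change of rings spectral sequences for $S\to A$ and $A\to R$. The exponents of all monomials in $\cP^S_A$, in $y(\cP^S_A-1)$, and in $\cP^S_\kk=(1+yz)^n$ lie in $\Omega$. Moreover, $\cP^S_M$ has $y$-degree at most $n$. This proves \eqref{it:k} and \eqref{it:M}.

Since $|\alpha|\geq-h$, equation \eqref{eq:column} bounds $l$, $|\alpha|$, and $|\alpha'|$ in terms of $i$. For $i\leq h+3$ it gives $l\leq2h+3$, $|\alpha|\leq1$, and $|\alpha'|\leq h+1$. By \eqref{it:k}, we have $0\leq p\leq\kappa l$. If $q\neq1$, then $\alpha\geq0$ or $\alpha<0$, so $\|\alpha\|\leq\max(|\alpha|,h)$. If $q=1$, then the two negative entries of $\alpha$ have sum at least $-m-2$, because $\gamma^1_\alpha$ is nonzero. The other two entries are then at most $|\alpha|+m+2$. This proves \eqref{it:terms}.
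\end{proof}

Call a multidegree $\lambda$ \defi{small} if $\|\lambda\|\leq4\kappa h=r/2$. By $r$-independence, distinct small multidegrees have distinct weights. All terms in columns $i\leq h+3$ have small multidegree, and a term with $p=0$ has $l=0$. Hence, for small $\alpha\in\ZZ^4$ with $|\alpha|\geq-h$,
\begin{equation}\label{eq:decode}
\Phi(\rho)_{i,\wt(\alpha)}=\gamma^{\,i-h-2|\alpha|}_\alpha(\rho)\qquad(0\leq i\leq h+3).
\end{equation}
For $\alpha=(a^u,a^v)$ and $i=n+3$, this entry is $\rho_{u,v}$. Thus $\Phi$ is injective.

From now on, let $P:=\kk[t_1,\dots,t_4]$ with its $\ZZ^4$-grading. Complexes of $P$-modules are $\ZZ^4$-graded and are indexed cohomologically.

\begin{lemma}\label{lem:complex}
Let $\rho$ be the corank matrix of a configuration. There is a bounded complex $\bG$ of finitely generated free $P$-modules such that
\[
\dim H^q(\bG)_\alpha=\begin{cases}\gamma^q_\alpha(\rho)&\text{if }|\alpha|\geq-h,\\0&\text{otherwise,}\end{cases}
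\]
and such that every generator lies in some $\bG^q_\alpha$ with $q\leq3$ and $|\alpha|\leq3-h$.
\end{lemma}

\begin{proof}
Write $P=\Pi\otimes\Pi'$, where $\Pi=\kk[t_1,t_2]$ and $\Pi'=\kk[t_3,t_4]$. Over each of these rings, $\RG$ denotes local cohomology at the ideal of the variables. We have $\RG(\Pi)=E[-2]$, where $E_a=\kk$ for $a<0$ and $E_a=0$ otherwise. Likewise $\RG(\Pi')=E'[-2]$. By the definition of $\tau$,
\[
K:=\bigoplus_{a<0}X_{\tau(a)}\otimes E_a\subseteq V\otimes E
\qquad\text{and}\qquad
K':=\bigoplus_{b<0}Y_{\tau(b)}\otimes E'_b\subseteq V\otimes E'
\]
are submodules of finite length. In the derived category of $\Pi$, consider the composition
\[
\theta\colon K[-2]\longrightarrow V\otimes E[-2]=\RG(V\otimes\Pi)\longrightarrow V\otimes\Pi .
\]
Then $\RG(\theta)$ is the shifted inclusion of $K$ in $V\otimes E$. Define $\theta'$ in the same way, and let $\bA$ be the cone of
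\[
(\theta\otimes1,\ 1\otimes\theta')\colon\big(K\otimes\Pi'\oplus\Pi\otimes K'\big)[-2]\longrightarrow V\otimes P.
\]
The cohomology of $\bA$ consists of $H^0(\bA)=V\otimes P$ and $H^1(\bA)=K\otimes\Pi'\oplus\Pi\otimes K'$. By the K\"unneth formula, $\RG(\bA)$ is the complex
\[
K\otimes E'\oplus E\otimes K'\longrightarrow V\otimes E\otimes E'
\]
placed in positions $3$ and $4$. In a degree $(a,b)<0$, this is the sum map $X_{\tau(a)}\oplus Y_{\tau(b)}\to V$, and in all other degrees both terms vanish.

Let $\bA'$ be the cone of $\RG(\bA)\to\bA$. The long exact sequence gives $\dim H^q(\bA')_\alpha=\gamma^q_\alpha(\rho)$ for all $q$ and $\alpha$. Tensoring with the Koszul complex $\mathbf K$ on $t_1,\dots,t_4$ turns $\RG(\bA)\to\bA$ into a quasi-isomorphism, so $\mathbf K\otimes\bA'$ is exact.

Let $\bA''\subseteq\bA'$ be the subcomplex formed by the degrees $\alpha$ with $|\alpha|\geq-h$. Its cohomology is finitely generated, since only finitely many of these degrees satisfy $\alpha<0$. Let $\bG$ be its minimal free resolution, which vanishes in positions $q>3$. The generators of $\bG$ are counted by the cohomology of $\mathbf K\otimes\bA''$. In degrees with $|\alpha|\geq4-h$, this complex coincides with $\mathbf K\otimes\bA'$, so there are no generators in such degrees.
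\end{proof}

\begin{lemma}\label{lem:realize}
If $\rho$ is the corank matrix of a configuration, then $\Phi(\rho)=\beta^R(M)$ for some $R$-module $M$.
\end{lemma}

\begin{proof}
The minimal $A$-free resolution $\bU$ of $\kk$ is a graded-commutative differential graded algebra in which odd elements have square zero \cite[Theorem~6.3.5]{Avr}. Since $e_k\geq2$, each $f_k$ is the boundary of a homogeneous element $z_k\in A_{\geq1}\bU_1$. In the standard resolution we may take the $\sigma_\mu$ with $|\mu|=1$ to be multiplication by the $z_k$, and those with $|\mu|\geq2$ to be zero. The result is a minimal $R$-free resolution $\bT$ of $\kk$. For $A=S$ it is the resolution of Tate \cite{Tat}. The ring $P$ acts on $\bT$ by $R$-linear chain maps, and
\[
\bT\otimes_R\kk=\Tor^A(\kk,\kk)\otimes\kk[t_5,\dots,t_c]^\vee\otimes P^\vee
\]
has zero differential.

Take $\bG$ from Lemma~\ref{lem:complex}, and let $\bF$ be the total complex of $\Hom_P(\bG,\bT)$. It contains one copy of $\bT$ for each generator of $\bG$. For a generator in $\bG^q_\alpha$, we raise the homological degrees in that copy by $q+2|\alpha|$ and the internal degrees by $\wt(\alpha)$. Since $t_k$ lowers the bidegree on $\bT$ by $(2,e_k)$, this makes $\bF$ a bounded below complex of finitely generated graded free $R$-modules.

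As $\Hom_P(\bG,P^\vee)$ is the graded dual of $\bG$, we obtain
\[
H(\bF\otimes_R\kk)=\Tor^A(\kk,\kk)\otimes\kk[t_5,\dots,t_c]^\vee\otimes H(\bG)^\vee,
\]
where the dual of $H^q(\bG)_\alpha$ has bidegree $(q+2|\alpha|,\wt(\alpha))$. Comparing with Definition~\ref{def:Phi},
\begin{equation}\label{eq:tor}
\dim H_{i-h}(\bF\otimes_R\kk)_j=\Phi(\rho)_{i,j}\qquad\text{for all }i\geq0.
\end{equation}

The filtration of $\bF$ by $q$ is finite, and its subquotients are sums of shifted copies of $\bT$. The copy attached to a generator in $\bG^q_\alpha$ has homology only in position $q+2|\alpha|\leq9-2h$. Hence $H_i(\bF)=0$ for $i>9-2h$, and in particular for $i\geq-h$. After removing a contractible summand, we may assume that $\bF$ is minimal. Then
\[
\bF_{-h}\longleftarrow\bF_{1-h}\longleftarrow\bF_{2-h}\longleftarrow\cdots
\]
is the minimal free resolution of a module $M$, and $\beta^R(M)=\Phi(\rho)$ by \eqref{eq:tor}.
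\end{proof}

The module $M$ in this proof is a syzygy module of order $h-9\geq n-1$. It is therefore maximal Cohen--Macaulay, or zero, whenever $R$ is Cohen--Macaulay.

For the converse, we are given a module about which we know only some Betti numbers. We first extract a multigraded complex from it.

\begin{lemma}\label{lem:multigraded}
Suppose that $\Phi(\rho)$ agrees with $\beta^R(M)$ in columns $0,\dots,h+3$. Then there is a bounded complex $\bN$ of free $P$-modules, generated in degrees $\alpha$ with $|\alpha|\leq-2m-2$, such that $\dim H^q(\bN)_\alpha=\gamma^q_\alpha(\rho)$ for all $q$ and all $\alpha\leq0$ with $|\alpha|\geq-2m-4$.
\end{lemma}

\begin{proof}
Form the standard resolution of $M$ from its minimal $A$-free resolution, and apply $\Hom_R(-,\kk)$. We get a bigraded complex
\[
\bH=\widetilde P\otimes\Ext_A(M,\kk)
\]
with a $\widetilde P$-linear differential of bidegree $(1,0)$. Its cohomology in bidegree $(i,j)$ has dimension $\beta^R_{i,j}(M)$. We call $i$ the \defi{position} and $j$ the internal degree. Fix a bihomogeneous basis $\{g\}$ of $\Ext_A(M,\kk)$, so that the elements $t^\mu g$ form a $\kk$-basis of $\bH$.

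Let $g$ have bidegree $(i,j)$ with $i\leq h+4$. Choose $i',j',T,l',p'$ as in Lemma~\ref{lem:bounds}\eqref{it:M}. Since $i'\leq n$, we have $\Phi(\rho)_{i',j'}\neq0$, so there is a term $(l,q,\lambda)$ in column $i'$ with $\wt(\lambda)=j'$. Let $\mathbf 1_T\in\ZZ^c$ be the indicator vector of $T$, and assign multidegrees by
\[
\lambda(g):=\lambda+(\mathbf 1_T,p')\qquad\text{and}\qquad\lambda(t^\mu g):=\lambda(g)+(\mu,0).
\]
The weight of $\lambda(t^\mu g)$ is the internal degree of $t^\mu g$, and all entries after the fourth are nonnegative. Suppose that $t^\mu g$ has position at most $h+4$. By Lemma~\ref{lem:bounds}\eqref{it:terms}, the first $c$ entries of its multidegree have absolute value at most $h+2+(h+4)/2\leq2h$, and the last entry is at most $\kappa(2h+3)+\kappa(h+4)\leq4\kappa h$. So this multidegree is small. It follows that, in positions at most $h+4$, the internal degree of a basis element determines its multidegree.

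Let $\bN\subseteq\bH$ be the free $P$-submodule generated by those $g$ of position at most $h+4$ for which $\lambda(g)\in\ZZ^4$. By the nonnegativity just noted, $\bN$ contains every basis element of position at most $h+4$ whose multidegree lies in $\ZZ^4$.

Consider a generator $g$ of $\bN$, of position $i$ and multidegree $\alpha\in\ZZ^4$. The data chosen for $g$ must satisfy $p'=0$, $T\subseteq\{1,2,3,4\}$, and $\lambda=\alpha-\mathbf 1_T\in\ZZ^4$. By the definition of $\Omega$, this gives $l=l'=0$. Thus $i=i'+|T|$ and $i'=h+q+2|\alpha|-2|T|$, with $0\leq q\leq3$. Therefore
\begin{equation}\label{eq:generators}
i\leq n\qquad\text{and}\qquad-4\leq i-h-2|\alpha|\leq3.
\end{equation}
In particular, $2|\alpha|\leq n+4-h=-4m-4$. The differential of $g$ has position at most $n+1$ and the same internal degree as $g$. It is therefore a combination of basis elements of multidegree $\alpha$. Hence $\bN$ is a $\ZZ^4$-graded subcomplex of $\bH$.

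Now give an element of $\bN$ of position $i$ and multidegree $\alpha$ the new cohomological index $q:=i-h-2|\alpha|$. The variables of $P$ preserve $q$, and the differential raises it by one. By \eqref{eq:generators}, $\bN$ becomes a complex of free $P$-modules concentrated in $-4\leq q\leq3$.

Finally, let $\alpha\leq0$ with $|\alpha|\geq-2m-4$. Then $\alpha$ is small, so in positions at most $h+4$ the complex $\bN_\alpha$ is the whole part of $\bH$ of internal degree $\wt(\alpha)$. For $-4\leq q\leq3$, the position $i=q+h+2|\alpha|$ lies between $n-4\geq0$ and $h+3$. Hence
\[
\dim H^q(\bN)_\alpha=\beta^R_{i,\wt(\alpha)}(M)=\Phi(\rho)_{i,\wt(\alpha)}=\gamma^q_\alpha(\rho)
\]
by \eqref{eq:decode}. For all other $q$, both $H^q(\bN)_\alpha$ and $\gamma^q_\alpha$ vanish.
\end{proof}

\begin{lemma}\label{lem:recover}
If $\Phi(\rho)$ agrees with $\beta^R(M)$ in columns $0,\dots,h+3$, then $\rho$ is the corank matrix of a configuration over $\kk$.
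\end{lemma}

\begin{proof}
Take $\bN$ from Lemma~\ref{lem:multigraded}, and set $V:=H^0(\bN)_0$. Fix $0\leq u,v\leq m$, and let $\nu:=-(a^u,a^v)$. This vector has positive entries and $|\nu|=2m+4$. Let $\bC$ be the degree $0$ part of the tensor product of $\bN$ with the Koszul complex on $t_1^{\nu_1},\dots,t_4^{\nu_4}$. The tensor product is quasi-isomorphic to $\bN/\<t_1^{\nu_1},\dots,t_4^{\nu_4}\>\bN$, whose degrees $\alpha$ all satisfy
\[
|\alpha|\leq(-2m-2)+(|\nu|-4)<0.
\]
Hence $\bC$ is exact.

The complex $\bC$ is the total complex of a cube. Its vertex indexed by $T\subseteq\{1,2,3,4\}$ is $\bN_{\alpha_T}[\,|T|\,]$, where $\alpha_T$ agrees with $-\nu$ on $T$ and is zero elsewhere. The edges of the cube remove elements from $T$. By Lemma~\ref{lem:multigraded} and the definition of $\gamma$, at most four vertices have cohomology:
\[
\begin{array}{c|c|c}
T&\alpha_T&\text{possible cohomological degrees in }\bC\\ \hline
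\emptyset&(0,0)&0\\
\{1,2\}&(a^u,0)&-1\\
\{3,4\}&(0,a^v)&-1\\
\{1,2,3,4\}&(a^u,a^v)&-2,\ -1.
\end{array}
\]

Let $\bC_u$ be the subcomplex formed by the vertices $T\subseteq\{1,2\}$. It depends on $u$ but not on $v$. Likewise, let $\bC'_v$ be formed by the vertices $T\subseteq\{3,4\}$. Define $X_u$ and $Y_v$ to be the images of the connecting maps
\[
H^{-1}(\bC_u/\bN_0)\longrightarrow V\qquad\text{and}\qquad H^{-1}(\bC'_v/\bN_0)\longrightarrow V.
\]
The sources have dimensions $\rho_{0,0}-\rho_{u,0}$ and $\rho_{0,0}-\rho_{0,v}$, so $X_0=Y_0=0$.

The quotient $(\bC_u+\bC'_v)/\bN_0$ is the direct sum of $\bC_u/\bN_0$ and $\bC'_v/\bN_0$, and it has cohomology only in degree $-1$. Thus $H^0(\bC_u+\bC'_v)=V/(X_u+Y_v)$. On the other hand, $\bC$ is exact, and the only vertex of $\bC/(\bC_u+\bC'_v)$ that can have cohomology is $T=\{1,2,3,4\}$. Therefore
\[
V/(X_u+Y_v)\cong H^{-1}\big(\bC/(\bC_u+\bC'_v)\big)\cong H^3(\bN)_{(a^u,a^v)},
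\]
and this space has dimension $\rho_{u,v}$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Configurations of subspaces and finitely presented rings}\label{sec:config}

Let $\Lambda$ and $\e_1,\dots,\e_s$ be as in \S\ref{sec:intro}. In this section we encode the dimension vectors of $\Lambda$ by corank matrices and prove Theorem~\ref{thm:universal}.

\begin{prop}\label{prop:encode}
From a presentation of $\Lambda$, one can compute an integer $m$ and an injective linear map $\rho\colon\QQ^s\to\QQ^{(m+1)\times(m+1)}$ with the following property. For every field $\kk$ and every $d\in\ZZ^s$, the matrix $\rho(d)$ is the corank matrix of a configuration over $\kk$ if and only if $d\in D_\kk(\Lambda)$.
\end{prop}

We first put the presentation in a standard form. Introduce generators for $-1$, for the $\e_i$, and for each intermediate result in the evaluation of the relations and of the $\e_i$. We obtain a finite set of symbols $\Xi$, containing $0$, $1$, and the $\e_i$, such that $\Lambda$ is the free ring on $\Xi\setminus\{0,1\}$ modulo finitely many \defi{relators}
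\[
y-wx-z\qquad(w,x,y,z\in\Xi).
\]
We may assume that no relator is equal to $1$ or to some $\e_i$ in the free ring. Indeed, any relator can be replaced by the pair $y'-wx-z$ and $y'-y$, with $y'$ a new symbol.

As $w,x,y,z$ range over $\Xi$, consider the following column vectors $p$ and row vectors $\ell$:
\[
p=(1,x,y)^t,\ (0,1,w)^t,\ (0,0,1)^t;
\qquad
\ell=(-z,-w,1),\ (-x,1,0),\ (1,0,0).
\]
There are equally many of each. Given $d\in\ZZ^s$, put $N:=|d|$. We call a pair $(\ell,p)$ \defi{prescribed} if one of the cases below applies to the product $\ell p$, computed in the free ring, and we then set
\[
\delta_{\ell,p}:=\begin{cases}
0&\text{if $\ell p$ is zero or a relator,}\\
N&\text{if }\ell p=1,\\
d_i&\text{if }\ell p=\e_i.
\end{cases}
\]

\begin{lemma}\label{lem:staudt}
Let $W$ be a $\kk$-vector space of dimension $3N$. Suppose that there are maps $\phi_p\colon\kk^N\to W$ and $\psi_\ell\colon W\to\kk^N$ with $\rank\psi_\ell\phi_p=\delta_{\ell,p}$ for all prescribed pairs. Then $d\in D_\kk(\Lambda)$.
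\end{lemma}

\begin{proof}
We are free to change the basis of the source of each $\phi_p$ and of the target of each $\psi_\ell$. The three coordinate rows and the three coordinate columns give an invertible block diagonal matrix $(\psi_\ell\phi_p)$. We may thus identify $W$ with $(\kk^N)^3$ so that these six maps are the projections and inclusions. Each $\phi_p$ is now a block column and each $\psi_\ell$ is a block row. Pairing with the coordinate vectors shows that an entry $0$ of $p$ or $\ell$ gives a zero block, and an entry $1$ gives an invertible block. Normalize the first nonzero block of each $\phi_p$ and the last nonzero block of each $\psi_\ell$ to be the identity.

Define matrix valued functions $\omega,\xi,\eta$ on $\Xi$ by
\[
\phi_{(0,1,w)}=(0,1,\omega(w))^t,\qquad\psi_{(-x,1,0)}=(-\xi(x),1,0),\qquad\psi_{(-y,0,1)}=(-\eta(y),0,1).
\]
All three vanish at $0$. The rows $(-x,1,0)$ and $(-y,0,1)$ annihilate $(1,x,y)^t$, and the row $(-z,-w,1)$ annihilates $(0,1,w)^t$ and $(1,0,z)^t$. Hence
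\[
\phi_{(1,x,y)}=(1,\xi(x),\eta(y))^t\qquad\text{and}\qquad\psi_{(-z,-w,1)}=(-\eta(z),-\omega(w),1).
\]
It follows that $\xi(1)$ and $\eta(1)$ are invertible, that $\rank\eta(\e_i)=d_i$, and that
\[
\eta(y)=\omega(w)\xi(x)+\eta(z)\quad\text{whenever $y-wx-z$ is zero or a relator.}
\]
These properties persist if we replace $\xi$, $\eta$, $\omega$ by $\xi(1)^{-1}\xi$, $\eta(1)^{-1}\eta$, $\eta(1)^{-1}\omega\,\xi(1)$. So we may assume that $\xi(1)=\eta(1)=1$. The identity $w=w\cdot1+0$ then gives $\omega=\eta$, and $x=1\cdot x+0$ gives $\xi=\eta$. Thus $\eta$ satisfies all relators, and it makes $\kk^N$ a $\Lambda\otimes\kk$-module with dimension vector $d$.
\end{proof}

A corank matrix specifies a rank for every pair, whereas the rank of $\ell p$ on a $\Lambda$-module need not be a function of $d$. We enlarge $W$ in order to cancel the ranks that are not prescribed.

\begin{proof}[Proof of Proposition~\ref{prop:encode}]
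A corank matrix is related by an invertible linear change of coordinates to the list of numbers
\[
\dim V,\qquad\dim X_u,\qquad\dim V/Y_v,\qquad\rank(X_u\to V/Y_v)\qquad(1\leq u,v\leq m).
\]
We define $\rho(d)$ by giving this list. Let $\Delta$ be the set of pairs $(\ell,p)$ that are not prescribed. The subspaces $X$ are indexed by the columns $p$ and the elements $\pi\in\Delta$. The subspaces $Y$ are indexed by the rows $\ell$ and the elements $\pi\in\Delta$. We require that
\[
\dim V=(3+2|\Delta|)N,\qquad\dim X_p=\dim V/Y_\ell=N,\qquad\dim X_\pi=\dim V/Y_\pi=2N.
\]
For each prescribed pair, $X_p\to V/Y_\ell$ must have rank $\delta_{\ell,p}$. For each $\pi=(\ell,p)\in\Delta$, the map $X_\pi\to V/Y_\pi$ must have rank $2N$, and the maps $X_p\to V/Y_\pi$ and $X_\pi\to V/Y_\ell$ must have rank $N$. All other ranks must be zero. These numbers are linear in $d$. Each $d_i$ occurs among them, since $(0,0,1)(1,0,\e_i)^t=\e_i$. So $\rho$ is injective.

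Let $U$ be a module with dimension vector $d$. Set $V:=U^3\oplus\bigoplus_{\pi\in\Delta}X_\pi$, where each $X_\pi$ is a copy of $U^2$. Let $Y_\pi$ be the sum of all summands other than $X_\pi$. Let $X_p$ be the image of the injection $U\to V$ whose component in $U^3$ is $p$, whose component in $X_{(\ell,p)}$ is $(1,\ell p)^t$ for each $(\ell,p)\in\Delta$, and whose other components vanish. Let $Y_\ell$ be the kernel of the surjection $V\to U$ that equals $\ell$ on $U^3$, equals $(0,-1)$ on each $X_{(\ell,p)}$, and vanishes on the other summands. The composition $X_p\to V/Y_\ell$ is $\ell p$ for a prescribed pair, and it is $\ell p-\ell p=0$ otherwise. The remaining conditions are immediate, so this configuration has corank matrix $\rho(d)$.

Conversely, take a configuration with corank matrix $\rho(d)$, and let $W:=\bigcap_\pi Y_\pi$. The map $\bigoplus X_\pi\to\bigoplus V/Y_\pi$ is a block diagonal isomorphism. Hence $V=W\oplus\bigoplus X_\pi$ and $\dim W=3N$, and $Y_\pi$ is the sum of all summands other than $X_\pi$. Let $\phi_p\colon X_p\to W$ be the projection, and let $\psi_\ell\colon W\to V/Y_\ell$ be the natural map. The map $X_p\to V/Y_\ell$ is the sum of $\psi_\ell\phi_p$ and of the compositions $X_p\to X_\pi\to V/Y_\ell$. Such a composition vanishes unless $\pi=(\ell,p)$. For a prescribed pair, we therefore have $\rank\psi_\ell\phi_p=\delta_{\ell,p}$. Lemma~\ref{lem:staudt} now shows that $d\in D_\kk(\Lambda)$.
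\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Take $m$ and $\rho$ from Proposition~\ref{prop:encode}, let $n:=\dim A_1$, and set
\[
r:=8\kappa(4m+n+8)\qquad\text{and}\qquad L:=\Phi\circ\rho.
\]
The first assertion follows from Theorem~\ref{thm:main}. Both Betti diagrams and dimension vectors are additive on direct sums. So, for $d\in\QQ^s$, we have $L(d)\in\BQ(R)$ exactly when $L(d')$ is a Betti diagram for some integral positive multiple $d'$ of $d$. This holds exactly when $d\in\pos(D_\kk(\Lambda))$.
\end{proof}

\section{Halfspaces and decomposition algorithms}\label{sec:alg}

We now apply Theorem~\ref{thm:universal} to the rings of Appendix~\ref{sec:rings}. When $A=S$, we have $\kappa=1$, and the Betti numbers of $\kk$ over $A$ are binomial coefficients. In this case $r$ depends only on $\Lambda$ and $n$, and $L$ depends only on $\Lambda$, $n$, and the degrees $e_k$. Neither depends on the field or on the forms $f_k$.

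\begin{proof}[Proof of Theorem~\ref{thm:ci}]
We use three rings $\Lambda$ and take the largest of the resulting values of $r$.

For \eqref{it:closed}, use the ring of Lemma~\ref{lem:notclosed}. The cone $L^{-1}(\BQ(R))\subseteq\QQ^2$ is not closed, whereas an intersection of halfspaces meets each finite dimensional subspace in a closed set.

For \eqref{it:char}, use the ring of Lemma~\ref{lem:weyl}. The same map $L$ serves for $R$ and $R'$, and $L^{-1}(\BQ(R))\neq L^{-1}(\BQ(R'))$.

For \eqref{it:undec}, let $Z\subseteq\NN$ be recursively enumerable but not recursive. Use the ring given by Lemma~\ref{lem:re} for $\Sigma=\{(1,v,v^2)\mid v\in Z\}$. For $u\in\NN$, the functional
\[
(d_1,d_2,d_3)\longmapsto u^2d_1-2ud_2+d_3
\]
takes the value $(v-u)^2$ at $(1,v,v^2)$. So $(1,u,u^2)$ lies in $\pos(\Sigma)$ only if it lies in $\Sigma$. It follows that
\[
L(1,u,u^2)\in\BQ(R)\iff u\in Z.
\]
Since $\Sigma$ spans $\QQ^3$, the image of $L$ has a basis of Betti diagrams $\beta^R(M_1),\beta^R(M_2),\beta^R(M_3)$. Expanding $L(1,u,u^2)$ in this basis and clearing denominators reduces membership in $Z$ to the problem in \eqref{it:undec}.
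\end{proof}

The decomposition algorithms of \cite{ES09} and \cite[\S4]{BBEG} either write a diagram as a positive combination of known Betti diagrams or detect that it is outside the cone. By Theorem~\ref{thm:ci}\eqref{it:undec}, there is no such procedure over $R$ in characteristic zero, whatever diagrams are chosen to replace the pure ones.

\begin{proof}[Proof of Theorem~\ref{thm:re}]
List the recursively enumerable subsets of $\NN^s$ as $\Sigma_1,\Sigma_2,\dots$, in such a way that the relation $d\in\Sigma_v$ is recursively enumerable in $(d,v)$. Define injective linear maps $\iota_v\colon\QQ^s\to\QQ^{s+2}$ by $\iota_v(d):=(d,\,v|d|,\,v^2|d|)$. Then $\Sigma:=\bigcup_v\iota_v(\Sigma_v)$ is recursively enumerable. By Lemma~\ref{lem:re} and Theorem~\ref{thm:universal}, there is an $r$ such that each ring $R$ in the statement has an injective linear map $L_0$ with $L_0^{-1}(\BQ(R))=\pos(\Sigma)$.

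Fix $u$. The functional $(d,y,z)\mapsto u^2|d|-2uy+z$ takes the value $(v-u)^2|d|$ at $\iota_v(d)$. It vanishes on the image of $\iota_u$, and it is positive on the nonzero elements of $\iota_v(\Sigma_v)$ for $v\neq u$. Hence $\iota_u^{-1}(\pos(\Sigma))=\pos(\Sigma_u)$, and we may take $L=L_0\circ\iota_u$.
\end{proof}

Over an arbitrary field, we obtain undecidability by letting the degrees vary.

\begin{cor}\label{cor:anyfield}
Fix any field $\kk$. No algorithm decides, given an integer matrix $\rho$ and degrees $e_1,\dots,e_4$ as in \S\ref{sec:res}, whether $\Phi(\rho)$ lies in the cone of Betti diagrams over $\kk[x_1,\dots,x_4]/\<x_1^{e_1},\dots,x_4^{e_4}\>$.
\end{cor}

\begin{proof}
By \cite[Theorem~A]{BW}, no algorithm decides whether a finitely presented group $G$ has a nontrivial finite quotient. The abelianization of $G$ is computable, so this remains true for perfect groups. Let $G$ be perfect, with generators $g_i$. Let $\Lambda$ be obtained from $\ZZ[G]$ by adjoining noncommuting variables $w_i$ subject to $\sum w_i(g_i-1)=1$, and take $s=1$. Then $D_\kk(\Lambda)\neq\{0\}$ if and only if $G$ has a nonzero finite dimensional representation over $\kk$ with no nonzero fixed vector.

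The image of such a representation is a nontrivial finitely generated linear group, so it has a nontrivial finite quotient by Malcev's theorem. Conversely, a nontrivial finite quotient of $G$ is not nilpotent. Its regular representation therefore has a nontrivial composition factor, and this has no nonzero fixed vector. By Proposition~\ref{prop:encode} and Theorem~\ref{thm:main}, $G$ has a nontrivial finite quotient if and only if $\Phi(\rho(1))$ lies in the cone. Both $\rho(1)$ and the degrees $e_k=(r+1)^k$ can be computed from the presentation of $G$.
\end{proof}

\appendix
\section{Cones of dimension vectors}\label{sec:rings}

Here we construct the finitely presented rings used in \S\ref{sec:alg}. The first rests on a Baumslag--Solitar relation and the second on the Weyl algebra. Relations of both kinds are used for related purposes in \cite{KPY}.

\begin{lemma}\label{lem:notclosed}
There is a ring $\Lambda$ with $s=2$ such that $\pos(D_\kk(\Lambda))$ is not closed for any field $\kk$.
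\end{lemma}

\begin{proof}
Let $\Lambda$ be generated by units $x$ and $y$, idempotents $z$ and $\e_1$, and an element $w$, subject to
\[
yxy^{-1}=x^2\qquad\text{and}\qquad xz-(1-z)x=\e_1w.
\]
Put $\e_2:=1-\e_1$. Suppose that $\e_1$ acts as zero on a finite dimensional module. Then $xzx^{-1}=1-z$, so $z$ commutes with $x^2$. The centralizer of the matrix $x$ is contained in that of $x^2$. Since $x$ and $x^2$ are conjugate, the two centralizers have the same dimension, and so they coincide. Hence $z=1-z$. Multiplying by $z$ gives $z=0$, and so the module is zero. Thus $(0,1)\notin\pos(D_\kk(\Lambda))$.

Now let $N$ be odd, and take a vector space with basis $v_0,\dots,v_{N-1}$, with indices read modulo $N$. Set $xv_i=v_{i+1}$ and $yv_i=v_{2i}$. Let $z$ be the coordinate projection onto the span of $v_0,v_2,\dots,v_{N-1}$. The operator $w:=xz-(1-z)x$ sends $v_{N-1}$ to $v_0$ and kills the other basis vectors. We may therefore take $\e_1$ to be the coordinate projection onto $\kk v_0$. So $(1,N-1)\in D_\kk(\Lambda)$ for all odd $N$, and $(0,1)$ lies in the closure of the cone.
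\end{proof}

\begin{lemma}\label{lem:weyl}
There is a ring $\Lambda$ with $s=2$ such that $\pos(D_\kk(\Lambda))$ determines $\chr\kk$.
\end{lemma}

\begin{proof}
Let $\Lambda:=\ZZ\<x,y,w\>/\<xy-yx-1,\ xwx-x\>$, with idempotents $\e_1:=1-wx$ and $\e_2:=wx$. On any module, the image of $\e_1$ is $\ker x$. Moreover, a suitable $w$ exists for every matrix $x$.

In characteristic zero, taking traces shows that $D_\kk(\Lambda)=\{0\}$. In characteristic $p>0$, every $v\in\ker x$ satisfies $x^{p-1}y^{p-1}v=(p-1)!\,v=-v$. So each nilpotent Jordan block of $x$ has size at least $p$, and $d_1\leq|d|/p$. Equality holds for $\kk[y]/\<y^p\>$ with $x=\partial/\partial y$. The maximum of $d_1/|d|$ on the cone is therefore $1/p$.
\end{proof}

\begin{lemma}\label{lem:re}
For every recursively enumerable set $\Sigma\subseteq\NN^s$, there is a ring $\Lambda$ such that $\pos(D_\kk(\Lambda))=\pos(\Sigma)$ for all fields $\kk$ of characteristic zero.
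\end{lemma}

\begin{proof}
We may assume that $0\notin\Sigma$. By the theorem of Davis, Putnam, Robinson, and Matiyasevich \cite{Mat}, together with Lagrange's four square theorem, there is an integer polynomial $\Theta(y_1,\dots,y_t)$ whose integer zeros project onto $\Sigma$ in the first $s$ coordinates.

Let $\Lambda$ be generated by orthogonal idempotents $\e_1,\dots,\e_s$ with sum $1$, by elements $A_i,B_i$ for $1\leq i\leq s$, and by elements $E_j,F_j,H_j,z_j$ for $1\leq j\leq2t$. Write $y_k:=z_{2k-1}+z_{2k}$ and $\sigma:=y_1+\dots+y_s$. We require that the $z_j$ commute with all generators, and that
\begin{gather*}
[H_j,E_j]=2E_j,\qquad[H_j,F_j]=-2F_j,\qquad[E_j,F_j]=H_j,\qquad(H_j+1)^2+4F_jE_j=z_j^2,\\
\Theta(y_1,\dots,y_t)=0,\qquad[A_i,B_i]=y_i-\sigma\e_i.
\end{gather*}
Recall that $(H+1)^2+4FE$ acts on a finite dimensional irreducible representation of $\mathfrak{sl}_2$ as the square of its dimension.

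Dimension vectors are unchanged by field extension and are additive on composition series. To prove that $D_\kk(\Lambda)\subseteq\pos(\Sigma)$, it thus suffices to treat a simple module over an algebraically closed field. Let $d$ be its dimension vector. Each $z_j$ acts as a scalar, and the first line of relations shows that this scalar is an integer. Hence $(y_1,\dots,y_s)\in\Sigma$, and $\sigma>0$. Taking traces in the last relation gives $\sigma d_i=|d|\,y_i$. So $d\in\pos(\Sigma)$.

Conversely, take an integer zero of $\Theta$, and write each $y_k$ as a sum $z_{2k-1}+z_{2k}$ of nonzero integers. Let $N>0$ be divisible by $\sigma$ and by all $z_j$. Let $E_j,F_j,H_j$ act on $\kk^N$ as a sum of irreducible representations of dimension $\pm z_j$, and let the $\e_i$ be coordinate projections of ranks $Ny_i/\sigma$. Then $y_i-\sigma\e_i$ is a diagonal matrix of trace zero. Any such matrix is the commutator of the shift matrix with a weighted shift in the opposite direction, and this supplies $A_i$ and $B_i$. The resulting module has dimension vector $(N/\sigma)(y_1,\dots,y_s)$.
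\end{proof}

\end{document}
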